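\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bR}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\GA}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\spn}[1]{\langle #1\rangle}

\title[Measurable quotients of lattice actions]{Measurable quotients of lattice actions on\\ infinite measure homogeneous spaces}
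\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rigidity theorems of Shalom--Steger, Furman, and Bader--Furman--Gorodnik--Weiss describe those quotients of a lattice action on $G/H$ whose fibers have finite measure. We study quotients without this restriction. For every lattice in $\SL_n(k)$, where $n\ge3$ and $k$ is a local field of characteristic zero, we find all measurable quotients of the linear action on $k^n$. They are the point, the quotients by closed groups of scalars, and, if the lattice preserves a lattice in $k^n$, tori and their quotients by finite groups. The classification extends to the spaces of flags with volume forms whose members have dimension less than $n/2$. For general semi-simple groups we characterize the algebraic quotients, and we weaken finiteness of the fibers to a power bound on their growth.
\end{abstract}

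\maketitle

\section{Introduction and Statement of the Main Results}

This paper concerns the finiteness hypothesis in the following theorem of Furman. The case of the linear action on $k^n$ is due to Shalom and Steger \cite{SS}.

\begin{thm}[Furman, \cite{Furman}]\label{T:Furman}
Let $\GA$ be a lattice in a semi-simple group $G$, let $H<G$ be a suitable subgroup, and let $m$ be the invariant measure on $G/H$. Let $p:G/H\to Y$ be a measurable $\GA$-equivariant map such that $p_*m$ is $\sigma$-finite. Then $p$ is isomorphic to a projection $G/H\to G/L$, where $L/H$ is compact.
\end{thm}

Suitable subgroups are recalled below; the basic example is the stabilizer of a vector in $\SL_n(\bR)$. The hypothesis on $p_*m$ excludes the map from $\bR^n$ to projective space. It also excludes the $\SL_n(\bZ)$-equivariant map $\bR^n\to\bR^n/\bZ^n$, which is not a quotient of the $G$-action at all.

Bader, Furman, Gorodnik and Weiss \cite{BFGW} extended Theorem~\ref{T:Furman} to general algebraic subgroups $H$. They retained the hypothesis, in the form that $p$ be relatively probability measure preserving. Margulis' Factor Theorem \cite[IV.2.11]{Margulis} needs no such hypothesis, but it concerns the compact spaces $G/Q$ with $Q$ parabolic. Its proof uses elements of $Q$ that shrink volume near the base point, and these have no counterpart in a unimodular $H$. To our knowledge the full list of quotients was not known even for $\SL_n(\bZ)$ acting on $\bR^n$.

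Here we obtain this list. The fibers of an arbitrary quotient define a random Radon measure on $G/H$, parametrized by $\GA\backslash G$. Our main point is that in the cases considered this random measure automatically has \emph{locally finite expectation} on the open $H$-orbit, since otherwise the fibers would grow faster than the space containing them. The result is a finite measure on $\GA\backslash G$ to which Ratner's theorem applies.

\begin{defns}\label{D:main}
Let a countable group $\GA$ preserve a Radon measure $m$ on a locally compact second countable space $X$. A \emph{quotient} is a Borel map $p$ from $X$ to a standard Borel $\GA$-space $Y$ such that $p(\ga x)=\ga p(x)$ for all $\ga\in\GA$ and a.e.\ $x$. It is \emph{trivial} if it is a.e.\ constant. Two quotients are \emph{isomorphic} if they generate the same $\sigma$-algebra modulo null sets. Isomorphism classes of quotients thus correspond to $\GA$-invariant von Neumann subalgebras of $L^\infty(X,m)$.

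Choose a continuous $\varphi>0$ with $\int\varphi\,dm=1$ and put $\nu=p_*(\varphi m)$. Disintegrating $\varphi m$ and dividing by $\varphi$ gives
\begin{equation}\label{e:dis}
 m=\int_Y\mu_y\,d\nu(y),
\end{equation}
where $\mu_y$ is a non-zero Radon measure carried by $p^{-1}(y)$. We call the $\mu_y$ the \emph{fiber measures}. Another choice of $\varphi$ multiplies each of them by a constant. The measure $p_*m$ is $\sigma$-finite exactly when a.e.\ $\mu_y$ is finite.
\end{defns}

\begin{exmp}[Algebraic and Toral Quotients]\label{E:quot}
\
\begin{description}
\item[Algebraic] These are the projections $G/H\to G/L$ with $L$ closed and $H<L<G$. The trivial quotient is among them.
\item[Toral] Let $k$ be $\bR$ or $\bC$ and suppose that $\GA<\SL_n(k)$ preserves a lattice $\Lambda$ in the additive group $k^n$. Let $D$ be a group of maps $v\mapsto av+b$ ($a\in k^*$, $b\in k^n$) which is normalized by $\GA$ and contains the translations by $\Lambda$ as a subgroup of finite index. We call $k^n\to k^n/D$ a toral quotient.
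\end{description}
\end{exmp}

All local fields in this paper have characteristic zero.

\subsection*{Homogeneous spaces of $\SL_n$}

\begin{mthm}[{\bf Linear actions: All Quotients}]\label{T:linear}
Let $k$ be a local field, $n\ge3$, and $\GA<\SL_n(k)$ a lattice. Every non-trivial quotient of the linear $\GA$-action on $k^n$ is isomorphic either to $(k^n\setminus\{0\})/C$ for a closed subgroup $C<k^*$, or to a toral quotient. If $\GA$ is uniform or $k$ is non-archimedean, then all quotients are algebraic.
\end{mthm}

The quotients covered by Theorem~\ref{T:Furman} are those with $C$ compact.

\begin{cor}\label{C:SLnZ}
For $n\ge3$ the non-trivial quotients of the action of $\SL_n(\bZ)$ on $\bR^n$ are
\[
 (\bR^n\setminus\{0\})/C,\qquad \bR^n/t\bZ^n,\qquad (\bR^n/t\bZ^n)/\{\pm1\},
\]
where $C<\bR^*$ is closed and $t>0$.
\end{cor}

\begin{rem}
The restriction $n\ge3$ is necessary, for the same reason as in Margulis' theorem. The group $\SL_2(\bZ)$ maps with infinite kernel onto the $(2,3,7)$ triangle group, which acts on a circle $S$ with no invariant probability measure. Amenability of the boundary action gives an equivariant map $\bR^2\to\bR P^1\to\operatorname{Prob}(S)$. This is a non-trivial quotient on which an infinite subgroup acts trivially, so it is neither algebraic nor toral.
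\end{rem}

\begin{exmp}\label{E:flags}
Let $n=n_1+\dots+n_r$ with $r\ge2$. Let $H<G=\SL_n(k)$ be the group of block upper triangular matrices whose diagonal blocks have sizes $n_1,\dots,n_r$ and determinant one. Then $G/H$ is a space of flags with a volume form on each member. Every suitable subgroup attached to this partition in \cite{Furman} contains $H$, so its homogeneous space is a quotient of $G/H$. If $n_1=1$ there is a projection $G/H\to k^n$, $gH\mapsto ge_1$.
\end{exmp}

\begin{mthm}[{\bf Spaces of flags: All Quotients}]\label{T:flags}
Let $H<G=\SL_n(k)$ be as in Example~\ref{E:flags} with $n_r>n/2$, and let $\GA<G$ be a lattice. If a quotient of the $\GA$-action on $G/H$ is not algebraic, then $n_1=1$, the field is $\bR$ or $\bC$, and the quotient is isomorphic to a composition $G/H\to k^n\to k^n/D$ whose second map is toral.
\end{mthm}

Passing to the dual representation gives the corresponding statement for $n_1>n/2$. In particular, all maximal parabolic subgroups of $\SL_n(k)$ are covered except the one of type $(n/2,n/2)$.

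\subsection*{Homogeneous spaces of semi-simple groups}
Let $G=\prod_{\al}G_\al$ be a finite product, where $G_\al$ is the group of $k_\al$-points of a connected, simply connected, almost $k_\al$-simple, $k_\al$-isotropic group over a local field $k_\al$. Rank one is allowed. Let $\GA<G$ be a lattice which is irreducible, in the sense that each $G_\al$ acts ergodically on $\GA\backslash G$.

Fix a minimal parabolic subgroup $P=\prod P_\al$, with unipotent radical $N=\prod N_\al$, and a proper parabolic subgroup $Q=\prod Q_\al$ containing $P$. Let $H$ be a closed unimodular subgroup with
\[
 N<H<Q,\qquad Q=PH .
\]
The \emph{suitable} subgroups associated to $Q$ in \cite{Furman} have these properties, and we need nothing else about them. Put $X=G/H$ and $o=eH$, and let $\pi_\al:X\to B_\al=G_\al/Q_\al$ be the projection.

To measure growth, embed each $G_\al$ algebraically in $\SL_\ell(k_\al)$. Let $\|g\|$ be the largest absolute value of an entry of a component of $g$, using the usual absolute value on $\bR$ and $\bC$ and the normalized one otherwise. Put $X_R=\{go:\|g\|\le R\}$.

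\begin{mthm}[{\bf General case: Algebraic Quotients}]\label{T:general}
Let $p:X\to Y$ be a non-trivial quotient of the $\GA$-action on $X=G/H$, with fiber measures $\mu_y$.
\begin{enumerate}
\item The quotient is algebraic if and only if, for some $\al$, almost every $\mu_y$ is carried by the preimage under $\pi_\al$ of a proper Zariski closed subset of $B_\al$ (depending on $y$).
\item If $\mu_y(X_R)=o(R^{1/(\ell-1)})$ as $R\to\infty$ for a.e.\ $y$, then the quotient is algebraic.
\end{enumerate}
\end{mthm}

For these $G$ and $\GA$, Theorem~\ref{T:Furman} is the case of (2) in which $\mu_y(X_R)$ stays bounded. For a lattice in $\SL_2(\bR)$ acting on $\bR^2$, sublinear growth suffices.

We do not obtain a complete list of quotients for every $H$ in higher rank. For example, we leave open the cases of $G/N$ and of the linear action of a symplectic lattice.

\subsection*{Organization of the paper}
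Section~\ref{S:prelim} collects the results we quote and a lemma on transvections. In Section~\ref{S:dual} we introduce the random measure attached to a quotient and prove that its expectation is locally finite. Section~\ref{S:pairs} applies Ratner's theorem to the points of a fiber that are in general position. The theorems above are deduced in Section~\ref{S:proofs}.

\section{Preliminaries}\label{S:prelim}

We write $\Omega=\GA\backslash G$ and denote by $\sigma$ its invariant probability measure. In $\SL_n(k)$ we write $U_{ij}=\{I+tE_{ij}:t\in k\}$ for $i\ne j$.

\subsection{Quoted results}
We use the following facts.
\begin{itemize}
\item[(HM)] The matrix coefficients of $G_\al$ on $L^2_0(\Omega,\sigma)$ vanish at infinity. In particular, every unbounded subgroup of $G_\al$ is ergodic on $\Omega$ (Howe--Moore \cite{HM}). It follows that $\GA$ is ergodic on $X$.
\item[(BD)] On a Grassmannian over a local field, a probability measure invariant under a unipotent one-parameter group is carried by the fixed points of that group. Hence, if $\Delta$ is a lattice in a closed linear group $M$, every $\Delta$-invariant subspace is invariant under all unipotent one-parameter subgroups of $M$ (Furstenberg's form \cite{Furstenberg} of Borel density).
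\item[(T)] A unitary representation of $\SL_2(k)\ltimes k^2$ with almost invariant vectors has a non-zero $k^2$-invariant vector \cite[\S1.4]{BHV}.
\item[(R)] Let $F<G=\SL_n(k)$ be generated by some of the groups $U_{ij}$. Then the support of an ergodic $F$-invariant probability measure on $\Omega$ is a single orbit of the stabilizer of that measure in $G$ (Ratner \cite{Ratner1,Ratner2}, Margulis--Tomanov \cite{MT}).
\end{itemize}
We also use Mackey's theorem that an invariant $\sigma$-algebra on a homogeneous space comes from an intermediate closed subgroup (see \cite{Zimmer}), and the Bruhat decomposition. The unipotent radicals of two opposite minimal parabolic subgroups generate $G_\al$ \cite[I.1.5, I.2.3]{Margulis}.

\subsection{The relatively independent joining}
Let $p:X\to Y$ be a quotient. Since $m$ is invariant, uniqueness of disintegration shows that $\ga_*\mu_y$ is a positive multiple of $\mu_{\ga y}$ for all $\ga\in\GA$ and a.e.\ $y$. Put
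\begin{equation}\label{e:join}
 \bar m=\int_Y\mu_y\otimes\mu_y\,d\nu(y)=\int_X\delta_x\otimes\mu_{p(x)}\,dm(x).
\end{equation}
This measure is carried by $\{(x,x'):p(x)=p(x')\}$. If $m(Z)=0$, then $Z\times X$ and $X\times Z$ are $\bar m$-null. In general $\bar m$ is only quasi-invariant under $\GA$, and it need not be locally finite.

\subsection{A Lemma on transvections}
For a subspace $\Pi$ of a finite dimensional $k$-vector space $V$, let
\[
 U(\Pi)=\{I+S: SV\subset\Pi,\ S\Pi=0\}.
\]
This abelian group is generated by the transvections $I+w\otimes\xi$ with $w\in\Pi$ and $\xi\in\Pi^\perp\subset V^*$.

\begin{lem}\label{L:transv}
Let $J<\GL(V)$ be a subgroup.
\begin{enumerate}
\item The set $\{\xi\in V^*:U(\ker\xi)<J\}$ is a subspace.
\item If $J$ is normal in a group $M<\GL(V)$ acting irreducibly, and $U(\Pi)<J$ for some $\Pi\ne0,V$, then $J$ contains $\SL(V)$.
\end{enumerate}
\end{lem}

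\begin{proof}
(1) The set is closed under scalars. Given independent elements $\xi,\xi'$ of it, choose $w\in\ker\xi$ with $\xi'(w)=1$. Then $u=I+w\otimes\xi$ lies in $J$, and $u^{-1}U(\ker\xi')u=U(\ker(\xi+\xi'))$.

(2) The family $\mathcal S=\{\Pi:U(\Pi)<J\}$ is $M$-invariant. It is closed under intersections, because $(\Pi\cap\Pi')^\perp=\Pi^\perp+\Pi'^\perp$. Take a non-zero $\Pi\in\mathcal S$ of least dimension. It has an $M$-translate $\Pi'\ne\Pi$, and $\Pi\cap\Pi'=0$. Choose $0\ne w\in\Pi$ and $\xi\in\Pi^\perp$ not vanishing on $\Pi'$. For $u=I+w\otimes\xi\in J$, the space $u\Pi'\cap\Pi'=\Pi'\cap\ker\xi$ belongs to $\mathcal S$ and has dimension $\dim\Pi-1$. So $\Pi$ is a line.

By (1) applied to $V^*$, the set $\{w:kw\in\mathcal S\}$ is a subspace. It is non-zero and $M$-invariant, hence equal to $V$. Thus $J$ contains all transvections.
\end{proof}

\section{Dual Families of Measures}\label{S:dual}

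We transfer the fiber measures from the $\GA$-space $G/H$ to the $H$-space $\Omega$. For probability measures this is the reciprocity used in \cite{BFGW}. At first $G$, $H$ and $\GA$ are as in Theorem~\ref{T:general}.

\begin{defn}
A \emph{dual family} for a quotient $p$ is a measurable family $\{\theta_\om\}_{\om\in\Omega}$ of Radon measures on $X$ such that $\theta_{\GA g}$ is a positive multiple of $g^{-1}_*\mu_{p(go)}$ for a.e.\ $g\in G$.
\end{defn}

Fix a Borel section $\om\mapsto g_\om$ of $G\to\Omega$ and put $y(\om)=p(g_\om o)$. The dual families are precisely those of the form
\begin{equation}\label{e:theta}
 \theta_\om=a(\om)\,(g_\om^{-1})_*\mu_{y(\om)}
\end{equation}
with $a>0$ measurable. Since $H$ fixes $o$, a dual family determines a measurable cocycle $c:\Omega\times H\to\bR$. For all $h,h'\in H$ and a.e.\ $\om$,
\begin{equation}\label{e:cocycle}
 \theta_{\om h}=e^{c(\om,h)}h^{-1}_*\theta_\om,\qquad
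 c(\om,hh')=c(\om,h)+c(\om h,h').
\end{equation}

\begin{lem}[Volume Growth]\label{L:growth}
Given a dual family and $\epsilon>0$, there are a compact set $C\subset G$ and $T<\infty$ such that, for every compact $E\subset X$,
\[
 \sigma\{\om:\theta_\om(E)>T\,m(CE)\}<\epsilon .
\]
\end{lem}

\begin{proof}
Choose $C$ and $T_1$ so that $g_\om\in C$ and $a(\om)\le T_1$ outside a set of measure less than $\epsilon/2$. For such $\om$ we have $\theta_\om(E)\le T_1\mu_{y(\om)}(CE)$. By \eqref{e:dis} and Markov's inequality,
\[
 \nu\{y:\mu_y(CE)>T_2\,m(CE)\}\le1/T_2 .
\]
The distribution of $y(\om)$ is absolutely continuous with respect to $\nu$. So for $T_2$ large, independently of $E$, the point $y(\om)$ falls in this set with probability less than $\epsilon/2$. Take $T=T_1T_2$.
\end{proof}

\subsection{Spaces of flags}\label{SS:flags}
From here to the end of Section~\ref{S:pairs} we work in the setting of Theorem~\ref{T:flags}. Put $d_i=n_1+\dots+n_i$ and $d=d_{r-1}$, so that $2\le 2d<n$. We identify $X$ with the orbit of
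\[
 o=(e_1\wedge\dots\wedge e_{d_i})_{i<r}\ \in\ \textstyle\bigoplus_{i<r}\bigwedge^{d_i}k^n .
\]
This orbit is the locally closed set of tuples $x=(x_i)$ of non-zero decomposable vectors whose subspaces form a flag. Let $\spn{x}$ denote the $d$-dimensional member of the flag. Multiplication by $t\in k^*$ preserves $X$ and commutes with $G$, so $m(tE)=\delta(t)m(E)$ for some $\delta(t)>0$.

Because $2d<n$, the group $G$ is transitive on the open conull set
\[
 X^{(2)}=\{(x,x')\in X\times X:\spn{x}\cap\spn{x'}=0\}.
\]
Take $(o,o')$ as base point, where $o'=(e_{d+1}\wedge\dots\wedge e_{d+d_i})_{i<r}$. Its stabilizer $F$ consists of the matrices
\begin{equation}\label{e:F}
 \begin{pmatrix}A&0&*\\0&A'&*\\0&0&A''\end{pmatrix},
\end{equation}
where $A''\in\SL_{n-2d}(k)$, and $A,A'$ are block upper triangular with diagonal blocks of sizes $n_1,\dots,n_{r-1}$ and determinant one. The group $F$ is generated by the $U_{ij}$ it contains. The orbit $X^0=Ho'\cong H/F$ is the open set $\{x:(o,x)\in X^{(2)}\}$.

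\begin{thm}[Finite Expectation]\label{T:finite}
Every quotient of $X$ has a dual family such that
\begin{enumerate}
\item $\theta_{\om h}=h^{-1}_*\theta_\om$ for every $h\in H$ and a.e.\ $\om$;
\item $\int_\Omega\theta_\om(E)\,d\sigma(\om)<\infty$ for every compact $E\subset X^0$.
\end{enumerate}
\end{thm}

\begin{proof}
Start with any dual family and its cocycle $c$.

\begin{clm}
After rescaling the family, $c(\om,h)=\chi(h)$ a.e., for a homomorphism $\chi:H\to\bR$.
\end{clm}

We begin with the usual argument for real cocycles of Kazhdan groups \cite[\S9.1]{Zimmer}. Property (T) of the stabilizer of a vector was applied to lattice actions on $\bR^n$ by Popa and Vaes \cite{PV}.

The skew product $(\om,s)h=(\om h,s+c(\om,h))$ defines a unitary representation of $H$ on $L^2(\Omega\times\bR)$. It is measurable, hence continuous. The normalized indicator of $\Omega\times[0,T]$ has matrix coefficient
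\[
 h\mapsto\int_\Omega\max\bigl(0,1-|c(\om,h)|/T\bigr)\,d\sigma(\om).
\]
As $T\to\infty$ this increases to $1$, uniformly on compact sets by Dini's theorem.

Since $n_r\ge2$, the group $H$ contains $\SL_2(k)\ltimes U_{1,n-1}U_{1n}$, with $\SL_2(k)$ acting on the last two coordinates. By (T) there is a non-zero $U_{1n}$-invariant $\Psi\in L^2(\Omega\times\bR)$. By (HM), $\int|\Psi(\om,s)|^2ds$ is a.e.\ a positive constant. Let $\beta(\om)$ be the least median of the measure $|\Psi(\om,s)|^2ds$. Then $\beta(\om u)=\beta(\om)+c(\om,u)$ for $u\in U_{1n}$. Replacing $\theta_\om$ by $e^{-\beta(\om)}\theta_\om$, we get $c=0$ on $U_{1n}$.

Call $h\in H$ \emph{good} if $c(\cdot,h)$ is a.e.\ constant. The good elements form a subgroup. Suppose that $h$ commutes with a group $U_{ij}<H$ of good elements. Comparing $c(\om,hu)$ with $c(\om,uh)$ shows that $c(\cdot,h)$ is $U_{ij}$-invariant, so $h$ is good by (HM). As $U_{1n}$ is central in the upper unitriangular group $N$, all elements of $N$ are good. As $n\ge3$, each $U_{i+1,i}$ commutes with one of $U_{1n}$, $U_{2n}$, $U_{1,n-1}$. Finally, $H$ is generated by $N$ and the $U_{i+1,i}$ it contains. The claim follows.

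\begin{clm}
$\chi=0$.
\end{clm}

Otherwise $\chi(u)=-\kappa<0$ for some elementary matrix $u\in H$. Choose a compact $E\subset X$ and $\epsilon>0$ with $\sigma\{\om:\theta_\om(E)>\epsilon\}>\epsilon$. By \eqref{e:cocycle}, $\theta_\om(u^jE)=e^{\kappa j}\theta_{\om u^j}(E)$. Lemma~\ref{L:growth} therefore gives
\[
 \epsilon e^{\kappa j}\le T\,m(Cu^jE)\qquad(j\ge1).
\]
Write $E\subset C'o$ with $C'\subset G$ compact, and let $K$ be a compact neighborhood of the identity in $H$. By Weil's integration formula, $m(Cu^jE)$ is at most a constant times the Haar measure of $Cu^jC'K$. This set lies in a norm ball of radius $O(j)$, whose Haar measure grows polynomially in $j$. This contradiction proves the claim, and with it (1).

\begin{clm}
There is a neighborhood $O$ of $o'$ for which $f(\om)=\theta_\om(O)$ is integrable.
\end{clm}

We compare an ergodic average of $f$ with the mass of a large dilate of a compact set. Comparisons of this kind appear in Veech's work on Siegel measures \cite{Veech}.

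For $|t|\ge1$, let $s_t$ be the diagonal matrix with $t$ in position $d+1$, with $t^{-1}$ in position $n$, and with $1$ elsewhere. Both positions are in the last block, so $s_t\in H$. In the standard basis of $\bigoplus\bigwedge^{d_i}k^n$, the map $x\mapsto t^{-1}(s_tx)$ is diagonal with entries in $\{1,t^{-1},t^{-2}\}$. It fixes $o'$, because $2d<n$. Let $O$ be the intersection of $X$ with a closed ball about $o'$ in the maximum norm, so small that $O$ is a compact subset of $X^0$. Then
\[
 O_t:=t^{-1}(s_tO)\subset O,\qquad m(O_t)=m(O)/\delta(t).
\]

Normalize the Haar measure $m_H$ so that $m_H(K)=1$, and put $E=KO$. There is a constant $c_1$ such that
\begin{equation}\label{e:Weil}
 m_H\{h\in K:h^{-1}x\in Z\}\le c_1m(Z)\qquad(x\in E,\ Z\subset X^0\text{ Borel}).
\end{equation}
Indeed, $x=h'o'$ with $h'$ in a fixed compact subset of $H$, so $h^{-1}h'$ also stays in a fixed compact set. Since $H$ is unimodular and $m|_{X^0}$ is the invariant measure on $H/F$, Weil's formula gives \eqref{e:Weil}.

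By (1), $f(\om hs_t)=\theta_\om(hs_tO)$. Fubini's theorem and \eqref{e:Weil} now give, for a.e.\ $\om$,
\begin{equation}\label{e:compare}
\begin{split}
 \int_Kf(\om hs_t)\,dh
 &=\int_Xm_H\{h\in K:h^{-1}(t^{-1}x)\in O_t\}\,d\theta_\om(x)\\
 &\le c_1m(O)\,\frac{\theta_\om(tE)}{\delta(t)} ,
\end{split}
\end{equation}
since the integrand vanishes outside $tE$. We have $m(C\cdot tE)=\delta(t)m(CE)$. So Lemma~\ref{L:growth} provides $c_2$, independent of $t$, such that the right side of \eqref{e:compare} is at most $c_2$ with probability at least $1/2$.

Let $f_j=\min(f,j)$ and $f_j^0=f_j-\int f_j\,d\sigma$, and let $\tau$ be the representation of $G$ on $L^2(\Omega)$. The squared $L^2$-norm of $\om\mapsto\int_Kf_j^0(\om hs_t)\,dh$ is
\[
 \int_K\int_K\bigl\langle\tau(s_t^{-1}h^{-1}h's_t)f_j^0,\,f_j^0\bigr\rangle\,dh\,dh'.
\]
The $(n,d+1)$ entry of $s_t^{-1}h^{-1}h's_t$ is $t^2$ times that of $h^{-1}h'$. The latter entry lies in the last diagonal block and is non-zero for a.e.\ $(h,h')$. By (HM) and dominated convergence, the double integral tends to $0$ as $|t|\to\infty$.

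Hence $\int_Kf_j(\om hs_t)\,dh\to\int f_j\,d\sigma$ in probability. Comparison with \eqref{e:compare} gives $\int f_j\,d\sigma\le c_2$ for every $j$, so $\int f\,d\sigma\le c_2$. This proves the claim.

By (1) the measure $\int\theta_\om\,d\sigma(\om)$ is $H$-invariant. Every compact subset of $X^0$ is covered by finitely many $H$-translates of $O$, so (2) follows.
\end{proof}

\begin{cor}\label{C:rho}
For every quotient of $X$ there is a finite $F$-invariant measure $\rho$ on $\Omega$, possibly zero, such that for every $\GA$-invariant Borel set $Z\subset X^{(2)}$
\[
 \bar m(Z)=0\quad\Longleftrightarrow\quad\rho\{\GA g:(go,go')\in Z\}=0 .
\]
\end{cor}

\begin{proof}
Take the family of Theorem~\ref{T:finite}. The measure $\Theta=\int\delta_\om\otimes\theta_\om|_{X^0}\,d\sigma(\om)$ on $\Omega\times X^0$ is invariant under $(\om,x)\mapsto(\om h^{-1},hx)$ for $h\in H$. Its projection to $X^0$ is an $H$-invariant Radon measure, hence a multiple of $m$. So $\Theta=\int_{X^0}\rho_x\otimes\delta_x\,dm(x)$ with finite measures $\rho_x$, and $\rho_{hx}=\rho_xh^{-1}$ for each $h$ and a.e.\ $x$. Since $H$ is transitive on $X^0$, we can make this identity hold everywhere by a change on a null set \cite[B.5]{Zimmer}. Then $\rho=\rho_{o'}$ is $F$-invariant.

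The set $Z'=\{(\GA g,x):(go,gx)\in Z\}\subset\Omega\times X^0$ is $H$-invariant. By \eqref{e:join} and the definition of a dual family, $\bar m(Z)=0$ if and only if $\Theta(Z')=0$. By $H$-invariance, this holds if and only if the section of $Z'$ over $o'$ is $\rho$-null.
\end{proof}

\section{Pairs in General Position}\label{S:pairs}

For systems of finite measure, it is a classical method to find quotients by applying measure rigidity to the relatively independent joining; see Witte \cite{Witte}. Corollary~\ref{C:rho} makes this method available here. We keep the notation of \S\ref{SS:flags}. When $n_1=1$, the projection $X\to k^n$ is $x\mapsto x_1$.

\begin{thm}\label{T:pairs}
Let $p$ be a non-trivial quotient of $X$ with $\bar m(X^{(2)})>0$. Then:
\begin{enumerate}
\item $n_1=1$, and $p(x)=p'(x_1)$ a.e.\ for a quotient $p'$ of $k^n$.
\item Let $D$ be the group of all maps $\phi(v)=av+b$, with $a\in k^*$ and $b\in k^n$, such that $p'\circ\phi=p'$ a.e. Then $x_1'\in Dx_1$ for $\bar m$-a.e.\ $(x,x')\in X^{(2)}$.
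\end{enumerate}
\end{thm}

The group $D$ is normalized by $\GA$. It is closed, because the affine group acts weak-$*$ continuously on $L^\infty(k^n)$.

\begin{proof}
Only countably many subalgebras $\sA\subset M_n(k)$ are spanned by elements of $\GA$. For each of them choose a maximal proper invariant subspace $W(\sA)\subset k^n$, possibly zero. Let $X'\subset X$ be a $\GA$-invariant conull Borel set on which $p$ is equivariant everywhere and
\begin{equation}\label{e:transversal}
 W(\sA)\cap\spn{x}=0\quad\text{or}\quad W(\sA)+\spn{x}=k^n\qquad\text{for every }\sA .
\end{equation}

The measure $\rho$ of Corollary~\ref{C:rho} is non-zero. It is carried by the set of $\GA g$ such that $go,go'\in X'$ and $p(go)=p(go')$. Almost every $F$-ergodic component $\rho'$ of $\rho$ is carried by the same set. Fix such a component, and choose a point $\GA g$ of this set whose $F$-orbit is dense in the support of $\rho'$. Put
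\[
 (x,x')=(go,go'),\qquad F'=gFg^{-1},\qquad M=g\operatorname{Stab}_G(\rho')g^{-1},
\]
and $\Delta=\GA\cap M$. Then $F'$ is the stabilizer of $(x,x')$, and $F'<M$. By (R), the map $\Delta u\mapsto\GA ug$ is a homeomorphism of $\Delta\backslash M$ onto the support of $\rho'$, and $\rho'$ corresponds to an $M$-invariant probability measure. So $\Delta$ is a lattice in $M$, the set $\Delta F'$ is dense in $M$, and
\begin{equation}\label{e:M}
 p(ux)=p(ux')\qquad\text{for Haar a.e. }u\in M .
\end{equation}

Let $\sA$ be the $k$-span of $\Delta$. Applying (BD) to left multiplication on $M_n(k)$ gives $F'\sA=\sA$. Hence $F'\subset\sA$, and by density $M\subset\sA$. Thus $W=W(\sA)$ is $M$-invariant, and $M$ is irreducible on $k^n/W$. Put $\Pi=\spn{x}\oplus\spn{x'}\ne k^n$. By \eqref{e:F}, $U(\Pi)<F'$.

\begin{clm}
We have $n_1=1$, and $W$ is the line spanned by $b=x_1'-ax_1$ for some $a\in k^*$.
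\end{clm}

If $W=0$, then $M=G$ by Lemma~\ref{L:transv}(2). Since $X^{(2)}$ is a conull $G$-orbit, \eqref{e:M} would make $p$ trivial. So $W\ne0$.

If $W\not\subset\Pi$, then invariance under $U(\Pi)$ gives $W\supset\Pi\supset\spn{x}$, contrary to \eqref{e:transversal}. So $W\subset\Pi$, and \eqref{e:transversal} gives $W\cap\spn{x}=W\cap\spn{x'}=0$.

Write a non-zero $w\in W$ as $v+v'$, with $v\in\spn{x}$ and $v'\in\spn{x'}$. Both terms are non-zero. Take an element of $F'$ acting on $\spn{x}$ by a matrix $A$ as in \eqref{e:F}, and trivially on $\spn{x'}$. It shows that $Av-v\in W\cap\spn{x}=0$. The matrices $A$ have a common non-zero fixed vector only if $n_1=1$, and then their fixed vectors are the multiples of $x_1$. Likewise $v'\in kx_1'$. So $W$ is a line in $kx_1+kx_1'$, different from $kx_1$ and $kx_1'$, as claimed.

\begin{clm}
$M$ contains the stabilizer $G_b$ of the vector $b$.
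\end{clm}

Let $J$ be generated by the $M$-conjugates of $F'$. Since $F'$ fixes $b$ and $M$ preserves $kb$, we have $J<G_b$. The image of $J$ in $\SL(k^n/W)$ contains $U(\Pi/W)$, so it is all of $\SL(k^n/W)$ by Lemma~\ref{L:transv}(2).

The kernel of $G_b\to\SL(k^n/W)$ is $U(W)$. The functionals $\xi\in W^\perp$ such that $I+tb\otimes\xi\in J$ for all $t\in k$ form an $M$-invariant subspace of $W^\perp=(k^n/W)^*$. This subspace contains $\Pi^\perp\ne0$, so it equals $W^\perp$. Hence $U(W)<J$, and $J=G_b$.

\medskip

By \eqref{e:M} and Fubini's theorem, for a.e.\ $u_0\in M$ the pair $(z,z')=(u_0x,u_0x')$ satisfies
\begin{equation}\label{e:Gb}
 p(uz)=p(uz')\qquad\text{for a.e. }u\in G_b .
\end{equation}
Fix such a pair. We have $z_1'=az_1+b'$, where $b'=u_0b$ spans $W$.

\begin{clm}
The map $p$ factors through a quotient $p'$ of $k^n$, and $p'(av+b')=p'(v)$ for a.e.\ $v$.
\end{clm}

Let $J'$ be the group of all $j\in G_b$ such that $p(ujz)=p(uz)$ for a.e.\ $u\in G_b$. By \eqref{e:Gb}, it contains the stabilizers of both $z$ and $z'$ in $G_b$. So it contains $U(\ker\xi)$ whenever $\xi$ vanishes on $\spn{z}+W$ or on $\spn{z'}+W$.

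These two spaces have dimension $d+1$, and their sum has dimension $2d$. Their intersection is therefore the plane $\Pi_0=kz_1+W$. By Lemma~\ref{L:transv}(1), $J'$ contains $U(\ker\xi)$ for every $\xi\in\Pi_0^\perp$. These groups generate the pointwise stabilizer of $\Pi_0$ in $G$, which is the stabilizer of $z_1$ in $G_b$. Consequently there is a Borel map $p':k^n\to Y$ with $p(uz)=p'(uz_1)$ for a.e.\ $u\in G_b$.

Since $d+1<n$, the group $G_b$ is transitive on the open conull set $\{\zeta\in X:b\notin\spn{\zeta}\}$, which contains $z$ and $z'$. So $p(\zeta)=p'(\zeta_1)$ for a.e.\ $\zeta\in X$. This determines $p'$ up to null sets and shows that it is $\GA$-equivariant. Now \eqref{e:Gb} reads
\[
 p'(uz_1)=p'(uz_1')=p'(a\,uz_1+b')\qquad\text{for a.e. }u\in G_b .
\]
As $G_bz_1=k^n\setminus W$, the claim follows.

\medskip

This proves (1), and shows that $z_1'\in Dz_1$ for a.e.\ $u_0\in M$. Consider the $\GA$-invariant Borel set $Z=\{(\zeta,\zeta')\in X^{(2)}:\zeta_1'\notin D\zeta_1\}$. The corresponding subset of $\Omega$ is null for a.e.\ component $\rho'$, hence $\rho$-null. Corollary~\ref{C:rho} gives $\bar m(Z)=0$, which is (2).
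\end{proof}

\section{Proofs of the Rigidity Results}\label{S:proofs}

We first treat the general setting of Theorem~\ref{T:general}. The next lemma is in the spirit of Zimmer's intermediate factor theorem \cite{ZimmerIFT}, although it needs no assumption on the rank.

\begin{lem}[Intermediate Quotients]\label{L:interm}
Let $Q'\ne G$ be a parabolic subgroup containing $P$ and $H$. If the projection $X\to G/Q'$ factors through a quotient $p$, then $p$ is algebraic.
\end{lem}

\begin{proof}
Fix a quasi-invariant probability measure $\eta$ on $Q'/H\subset X$. For $g\in G$, let $\sB_g$ be the $\sigma$-algebra on $(Q'/H,\eta)$, taken modulo null sets, which is generated by $z\mapsto p(gz)$. The conditional expectation onto $\sB_g$ depends measurably on $g$ in the strong operator topology. Indeed, it is the limit of the conditional expectations given by a refining, generating sequence of finite partitions of $Y$.

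We have $\sB_{\ga g}=\sB_g$ for $\ga\in\GA$ and a.e.\ $g$, and $\sB_{gq}=q^{-1}\sB_g$ for all $g\in G$ and $q\in Q'$. The unipotent radical of $Q'$ is normal in $Q'$ and contained in $H$, so it acts trivially on $Q'/H$. By (HM), $\sB_g$ is a.e.\ equal to a fixed $\sigma$-algebra $\sB$. It follows that $\sB$ is $Q'$-invariant, and that the conull set $\{g:\sB_g=\sB\}$ is a union of cosets $gQ'$. By Mackey's theorem, $\sB$ is generated by a projection $Q'/H\to Q'/L$ with $L$ closed.

The $\sigma$-algebras generated by $p$ and by $X\to G/L$ both contain that of $G/Q'$, and they agree on a.e.\ fiber over $G/Q'$. Their conditional expectations are computed fiber by fiber, so the two $\sigma$-algebras coincide.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:general}}
Let $w_\al\in G_\al$ represent the longest element of the Weyl group, and let $B_\al^0=N_\al w_\al Q_\al/Q_\al$ be the open cell of $B_\al$.

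\medskip

(1) Suppose that $Y=G/L$ with $L\ne G$. Assume that $\pi_\al(Lo)$ meets $B^0_\al$. Since $Q=PH$ and $H<L$, some element of $L$ then has its $\al$-component in $N_\al w_\al P_\al$. Conjugating $N_\al$ by this element, we see that $L$ contains the unipotent radicals of two opposite minimal parabolic subgroups of $G_\al$. So $G_\al<L$. This cannot hold for every $\al$. Hence, for some $\al$, each fiber $gLo$ projects into the proper Zariski closed set $g(B_\al\setminus B_\al^0)$.

Conversely, assume the condition holds for $\al$. Embed $B_\al$ equivariantly in the projective space of a $k_\al$-representation of $G_\al$. Let $\mathcal R_j$ be the space of forms of degree $j$, modulo those vanishing on $B_\al$. Let $I(y)\subset\mathcal R_j$ consist of the forms vanishing at $\pi_\al(x)$ for $\mu_y$-a.e.\ $x$. The map $y\mapsto I(y)$ is measurable and $\GA$-equivariant. By ergodicity $\dim I(y)$ is a.e.\ constant, and we choose $j$ so that this constant is positive.

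We now argue as in \cite[Theorem 1.1]{BFGW}. The map $\Phi(\GA g)=g^{-1}I(p(go))$ from $\Omega$ to a Grassmannian satisfies $\Phi(\om h)=h^{-1}\Phi(\om)$ for $h\in H$. By (BD), applied to $\Phi_*\sigma$, almost all its values are fixed by $N_\al$. So $\Phi$ is $N_\al$-invariant. By (HM) it is a.e.\ equal to a constant $I_0$, which is fixed by $H$. Thus $I(p(go))=gI_0$ for a.e.\ $g$.

The zero set $Z_0\subset B_\al$ of $I_0$ is non-empty, proper and $H$-invariant. By the Bruhat decomposition, $N$ and $P$ have the same orbits on $B_\al$. So the stabilizer $Q'$ of $Z_0$ in $G$ contains $P$ and $H$, and is a proper parabolic subgroup. The subspace $gI_0$ determines $gQ'$. Hence $X\to G/Q'$ factors through $p$, and Lemma~\ref{L:interm} applies.

\medskip

(2) Suppose that $p$ is not algebraic. Fix $\al$ with $Q_\al\ne G_\al$, and a dual family $\theta_\om$. If a.e.\ $\theta_\om$ vanished on $\pi_\al^{-1}(B_\al^0)$, the condition in (1) would hold. So there is a compact $O\subset\pi_\al^{-1}(B_\al^0)$ with $\theta_\om(O)>0$ on a set of positive measure.

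A non-trivial algebraic subgroup of $N_\al$ acts simply transitively on $B^0_\al$, namely the unipotent radical of the standard parabolic opposite to $w_\al Q_\al w_\al^{-1}$. Take a non-trivial one-parameter subgroup $\{u_t\}_{t\in k_\al}$ of it. Then $\{t:u_tO\cap O\ne\emptyset\}$ is bounded, and $\|u_t\|=O(1+|t|^{\ell-1})$. With the convention $0/0=0$, put
\[
 S_R(\om)=\int_{|t|\le R}\theta_\om(u_tO)\,dt,\qquad
 \psi_R(\om)=\frac{\theta_\om(O)}{S_{2R}(\om)} .
\]
The cocycle in \eqref{e:cocycle} cancels in this ratio. So $\psi_R(\om u_s)\le\theta_\om(u_sO)/S_R(\om)$ for $|s|\le R$. Integrate over $|s|\le R$ and over $\om$. The ball $\{|s|\le R\}$ has measure at least a constant times $R$, so
\[
 \sup_{R\ge1}\ \int_\Omega R\,\psi_R\,d\sigma<\infty .
\]

On the other hand, $S_{2R}(\om)$ is at most a constant times $\theta_\om(\bigcup_{|t|\le2R}u_tO)$. For $|t|\le 2R$, the sets $g_\om u_tO$ lie in $X_{R'}$ with $R'=O_\om(R^{\ell-1})$. By \eqref{e:theta}, the growth hypothesis would give $S_{2R}(\om)=o(R)$ for a.e.\ $\om$. Then $R\psi_R\to\infty$ on a set of positive measure, which contradicts Fatou's lemma. \qed

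\subsection*{Proof of Theorem~\ref{T:linear}}
The space $X=k^n\setminus\{0\}$ corresponds to the partition $n=1+(n-1)$, and $X^{(2)}$ is the set of linearly independent pairs. The only proper non-zero $H$-invariant subspace is $ke_1$. So by Lemma~\ref{L:transv}(2), a closed group $L\ne G$ containing $H$ preserves $ke_1$. The non-trivial algebraic quotients are therefore the spaces $X/C$ with $C<k^*$ closed.

Let $p$ be a non-algebraic quotient. By Theorem~\ref{T:general}(1) we have $\bar m(X^{(2)})>0$, since otherwise a.e.\ fiber measure would be carried by a line. Let $D$ be the group from Theorem~\ref{T:pairs}, and let $\Lambda<k^n$ be its subgroup of translations. Then $\Lambda$ is closed and $\GA$-invariant. It is not all of $k^n$, because $p$ is non-trivial.

Let $k_0$ be the closure of $\bQ$ in $k$. By (BD), the only $\GA$-invariant $k_0$-subspaces of $k^n$ are $0$ and $k^n$. By Theorem~\ref{T:pairs}(2), $D$ contains a map $\phi(v)=av+b$ with $b\ne0$. For $\ga\in\GA$, the element $\ga\phi\ga^{-1}\phi^{-1}\in D$ is the translation by $\ga b-b$. Hence $\Lambda\ne0$. It follows that $\Lambda$ spans $k^n$ over $k_0$, and that the largest $k_0$-subspace contained in $\Lambda$ is zero.

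If $k_0=\bQ_p$, a closed subgroup containing no line is compact. Then $\GA$ would preserve a compact spanning set and would be bounded, which is absurd. So $k_0=\bR$, and $\Lambda$ is a lattice in $k^n$. The group $D/\Lambda$ embeds in the finite group $\{a\in k^*:a\Lambda=\Lambda\}$. Thus $k^n/D$ is a toral quotient, and $p$ factors through it.

We check that $v'\in Dv$ for $\bar m$-a.e.\ $(v,v')$. For independent pairs this is Theorem~\ref{T:pairs}(2). Fix $0\ne\lambda\in\Lambda$. Translation by $\lambda$ preserves $m$ and $p$, and hence a.e.\ $\mu_y$. So the map $(v,v')\mapsto(v,v'+\lambda)$ preserves $\bar m$. It takes every dependent pair with $v\notin k\lambda$ to an independent pair, which settles the dependent pairs as well. Therefore a.e.\ $\mu_y$ is carried by one $D$-orbit, and $p$ is isomorphic to $k^n\to k^n/D$.

Finally, such a $\GA$ is not uniform. If $G=C\GA$ with $C$ compact, then $G\lambda\subset C(\Lambda\setminus\{0\})$ would be bounded away from $0$, whereas $G\lambda=k^n\setminus\{0\}$. \qed

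\subsection*{Proof of Corollary~\ref{C:SLnZ}}
Let $\Lambda$ be an $\SL_n(\bZ)$-invariant lattice in $\bR^n$. Applying elementary matrices shows that $v\in\Lambda$ implies $v_je_i\in\Lambda$ for all $i\ne j$. Hence $\Lambda=t\bZ^n$ for some $t>0$. If the group $D$ in the preceding proof is larger than $\Lambda$, it is generated by $\Lambda$ and a map $v\mapsto-v+b$. We have $\ga b-b\in\Lambda$ for all $\ga\in\SL_n(\bZ)$, and elementary matrices then give $b\in\Lambda$. \qed

\subsection*{Proof of Theorem~\ref{T:flags}}
Let $p$ be a non-algebraic quotient. If $\bar m(X^{(2)})=0$, then a.e.\ fiber measure is carried by a set of the form $\{x':\spn{x'}\cap\spn{x}\ne0\}$. This is the preimage of a proper subvariety of the flag variety, contrary to Theorem~\ref{T:general}(1). So Theorem~\ref{T:pairs} applies: $n_1=1$, and $p$ is the composition of $X\to k^n$ with a quotient $p'$ of $k^n$. Since $p$ is not algebraic, neither is $p'$. By Theorem~\ref{T:linear}, $p'$ is toral. \qed

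\end{document}
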